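# Codimension-three regularity in the mean for harmonic maps, and the energy identity for their heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a stationary harmonic map into any closed manifold is approximately continuous, and has a unique tangent energy measure, outside a set of Hausdorff codimension at least three. The same holds for weak limits of such maps. We also prove the energy identity and the no-neck property for the harmonic map heat flow and its Ginzburg–Landau approximation, in every dimension and for every closed target. Finally, we bound $\int|\nabla^k u|^{2/k}$ in terms of the energy for every $k$. All three results come from one linearization of maps whose energy concentrates near a plane.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $m\ge3$, put $n=m-2$, and let $N\subset\mathbb R^d$ be a closed smooth submanifold. Our local statements also cover Euclidean domains.

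Fix a smooth $W\ge0$ that vanishes exactly on $N$, equals $\operatorname{dist}(\cdot,N)^2$ near $N$, and is constant outside a compact set. A *solution with parameter* $\varepsilon>0$ is a smooth solution of
$$u_t=\Delta u-\varepsilon^{-2}\nabla W(u).$$
A solution with parameter $\varepsilon=0$ is either a smooth harmonic map heat flow into $N$ or a time-independent, possibly singular, stationary harmonic map. Put
$$e=|\nabla u|^2+Q,\qquad Q=2\varepsilon^{-2}W(u)\quad(Q=0\text{ if }\varepsilon=0),$$
and $P_r(x,t)=B_r(x)\times(t-r^2,t]$.

### Previous results

*Singular sets.* The singular set of a stationary harmonic map is $\mathcal H^{m-2}$-null [B]. It was long conjectured to have dimension at most $m-3$. Jiang, Li and Yu [JLY] recently constructed examples whose discontinuity set has dimension $m-2$. Outside a set of dimension $m-3$, stratification [L, NV1] gives a flat tangent along some sequence of scales. It gives no uniqueness, rate, or limiting value for the map.

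*Energy identity.* Lin [L] proved that the energy lost by a sequence of stationary maps is an $n$-rectifiable measure. Its density is a sum of energies of harmonic spheres. This is due to Lin and Rivière [LR] for round sphere targets, to Naber and Valtorta [NV2] in general, and to X. Li [Li1] for time-independent Ginzburg–Landau solutions. For flows with $m\ge3$, Lin and Wang [LW1] proved rectifiability, and the identity for round sphere targets. For flows on surfaces, see [DT, QT].

*Derivative estimates.* The Lin–Rivière conjecture, $\int|\nabla^2u|\le C$ for stationary maps, was recently proved by Dai, Wang and Wang [DWW] and by X. Li [Li2].

### New results

The first theorem says that the codimension-three conjecture is true if continuity is replaced by continuity in the mean.

**Theorem A.** Let $u_j$ be stationary harmonic maps with bounded energy on an open set $U\subset M$. Suppose $u_j\rightharpoonup u$ and $|\nabla u_j|^2dx\rightharpoonup\mu$; the sequence may be constant. For each $\alpha\in(0,1)$ there is a set $E_\alpha$ with $\dim_{\mathcal H}E_\alpha\le m-3+\alpha$ such that the following hold at each $x\in U\setminus E_\alpha$.

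1. There is $u^*(x)\in N$ with $r^{-m}\int_{B_r(x)}|u-u^*(x)|=O(r^\alpha)$.
2. Either $u_j\to u$ smoothly near $x$, or $\mu$ has a unique tangent measure $\theta\mathcal H^n|_{L_x}$, where $L_x$ is an $n$-plane and, in normal coordinates,
$$r^{-m}\int_{B_r(x)}\operatorname{dist}(\cdot,L_x)^2\,d\mu=O(r^{2\alpha}).$$

In particular, outside the set $\bigcap_\alpha E_\alpha$, which has dimension at most $m-3$, the map $u$ is approximately continuous and $\mu$ has a unique tangent measure.

The bound $m-3$ is attained by the map $x/|x|$ on $\mathbb R^3$, extended trivially to $\mathbb R^m$. By [JLY], approximate continuity cannot be replaced by continuity. We do not address the original conjecture for analytic targets.

**Theorem B.** Let $u$ be a solution on $P_8$ with $\int_{P_8}e\le\Lambda$, and assume $\operatorname{inj}M>10$. Then
$$\int_{P_1}|\nabla^2u|\le C(M,N,W,\Lambda),$$
uniformly in $\varepsilon$. If $\varepsilon=0$, then, integrating over the regular set,
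$$\int_{P_1}|\nabla^ku|^{2/k}\le C(k,M,N,\Lambda)\qquad\text{for every }k\ge2.$$

The stationary case with $k=2$ is the result of [DWW, Li2]. A single concentrating bubble shows that the exponent $2/k$ cannot be increased.

Maps $f_j$ on a planar disc $D$ have a *bubble decomposition of energy $\theta$* if $\int_D|\nabla f_j|^2\to\theta$ and there are nonconstant harmonic maps $\phi_1,\dots,\phi_K:\mathbb R^2\cup\{\infty\}\to N$, points $z_j^k$, scales $\lambda_j^k\to0$ and constants $c_j$ such that
$$\theta=\sum_{k=1}^K\int|\nabla\phi_k|^2,\qquad f_j-c_j-\sum_{k=1}^K\phi_k\Big(\frac{\cdot-z_j^k}{\lambda_j^k}\Big)\to0\quad\text{in }W^{1,2}\cap L^\infty(D).$$
The convergence in $L^\infty$ is the no-neck property.

Now let $u_j$ be solutions with $\varepsilon_j\to0$ (possibly $\varepsilon_j=0$) and locally bounded space-time energy. By [L, LW1], along a subsequence and for a.e. $t$,
$$e_j(t)\,dx\rightharpoonup|\nabla u(t)|^2dx+\nu_t,$$
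where $u$ is the weak limit and $\nu_t=\theta(\cdot,t)\mathcal H^n|_{\Sigma_t}$ is rectifiable.

**Theorem C.**

1. For a.e. $t$ and $\nu_t$-a.e. $x$, the density $\theta(x,t)$ is a finite sum of energies of harmonic spheres in $N$. More precisely, along a subsequence there are two-dimensional discs shrinking to $x$ on which the rescaled restrictions of $u_j(t)$ have a bubble decomposition of energy $\theta(x,t)$.
2. Let $u$ be a smooth harmonic map heat flow on $M\times[0,t_*)$, with $t_*<\infty$. Then $|\nabla u(t)|^2dx\rightharpoonup|\nabla u(t_*)|^2dx+\nu$ as $t\uparrow t_*$, and $\nu$ is $n$-rectifiable. The conclusion of part 1 holds at $\nu$-a.e. point, along some sequence of times $t_j\uparrow t_*$.

To my knowledge, Theorem A, Theorem B for $k\ge3$, and the no-neck assertion for general targets are new even for stationary maps. So are Theorems B and C for flows into general targets.

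### Method

We follow Allard's blow-up method [A1], using Jones' $\beta$-number of the energy measure as the excess. The linearized object has three parts: a harmonic center of mass, a harmonic exterior field, and a transverse standard deviation $v$.

The key facts are that $v$ is subharmonic and that $\Delta v^2$ controls the logarithmic singularity of the exterior field. Thus $\beta$ decays like $r$ where $v$ vanishes identically, and grows like $1/r$ where $v>0$. This dichotomy makes every positive power of $\beta$ summable over scales, which gives Theorems B and C. The Riesz measure of $v$ controls the transition between the two regimes, which gives Theorem A.

The splitting into tangential, radial and angular energy comes from [NV2], and the relation between $\beta$ and monotonicity from [NV1]. Related second-moment tests appear in [DWW], and a variance function appears in [Li2]. The use of slices and Lorentz spaces follows [L, LR]. We do not use the main theorems of [NV2, DWW, Li2].

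## 2. Preliminaries

After localizing and dilating, we work under the hypotheses of Theorem B. Constants may depend on $M,N,W,\Lambda$ and on fixed exponents. They are independent of $\varepsilon$ and of further dilations.

Put $A(\xi,\xi')=\partial_\xi u\cdot\partial_{\xi'}u$ and $T=e\,g-2A$. Every solution satisfies
$$\partial_te=-2|u_t|^2+2\operatorname{div}(u_t\cdot\nabla u),\qquad\operatorname{div}T=-2u_t\cdot\nabla u,\qquad\operatorname{tr}T=ne+2Q.\tag{2.1}$$
We use the standard consequences of monotonicity and small-energy regularity [S, CS, B, LW2].

**(R1)** $\int_{P_6}|u_t|^2\le C$, and $\int_{B_r(x)}e(t)\le Cr^n$ for $(x,t)\in P_6$ and $r\le1$.

**(R2)** If $r^{-m}\int_{P_r}e$ is sufficiently small, then $u$ is smooth on $P_{r/2}$, and $r^2e\le Cr^{-m}\int_{P_r}e$ there.

We also need an elementary interior estimate.

**(R3)** If $u$ is smooth and $e\le a^2\le1$ on $P_1$, then on $P_{3/4}$
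$$|(\partial_t-\Delta)u|\le Ca\min(1,a+\varepsilon),\qquad Q\le C\varepsilon^2a^2,\qquad\|\nabla u(t)\|_{C^{1/2}}\le Ca.$$
If $\varepsilon=0$, then also $|\nabla^ku|\le C_ka$.

For $\varepsilon=0$, or $\varepsilon$ bounded below, this is linear theory, since $|\nabla W|\le C\sqrt W$. For small $\varepsilon>0$, the function $f=\operatorname{dist}(u,N)\le\varepsilon a$ satisfies $(\partial_t-\Delta+2\varepsilon^{-2})f\le Ca^2$ where it is positive. Compare it with $C\varepsilon^2a^2+\varepsilon a(\zeta+C\varepsilon^2)$, where $\zeta\ge0$ vanishes on $P_{7/8}$ and equals $1$ on the parabolic boundary. This gives $f\le C\varepsilon^2a(a+\varepsilon)$ on $P_{7/8}$, and linear theory finishes the proof.

If $\varepsilon$ is bounded below, linear theory also bounds $e$ locally without any smallness assumption.

### A fixed time

Fix $t\in(-1,0]$ and set
$$\mu=e(t)\,dx,\qquad\omega=\Big(|u_t(t)|^2+\int_0^1|u_t(t-s)|^2s^{-1/2}ds\Big)dx,\qquad\Omega=1+\omega(B_5).$$
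By (R1), $\int_{-1}^0\Omega\,dt\le C$. Define
$$\Theta(x,r)=r^{-n}\mu(B_r(x)),\qquad\kappa(x,r)^2=r^2+r^{1-n}\omega(B_r(x)),$$
$$\beta(x,r)^2=\min_Lr^{-m}\int_{B_r(x)}\operatorname{dist}(\cdot,L)^2d\mu.$$
The minimum is over affine $n$-planes in normal coordinates at $x$. Note that $\beta^2\le\Theta\le C$.

Test the first identity in (2.1) with a squared spatial cutoff and use Cauchy–Schwarz. This gives
$$\sup_{t-r^2<s\le t}\int_{B_{r/2}}e(s)\le C\mu(B_r)+C\int_{P_r}|u_t|^2\le C\mu(B_r)+Cr\,\omega(B_r).$$
So by (R2) there is $c_0>0$ such that
$$\Xi:=\Theta(x,r)+r^{1-n}\omega(B_r(x))\le c_0\ \Longrightarrow\ u\text{ is smooth and }r^2e\le C\Xi\text{ on }P_{r/4}(x,t).\tag{2.2}$$

### Blow-ups

To *blow up* a ball means to dilate it parabolically to a fixed size in normal coordinates, and possibly to apply a rigid motion. We keep the number $\kappa$ of the original ball.

After blowing up, the new $\omega$ has mass $O(\kappa^2)$, and the metric is Euclidean up to $O(\kappa^2)$ in $C^2$. Changes of normal coordinates are rigid motions up to $O(\kappa^2)$. Thus $\beta$-numbers of subballs of fixed size can be computed in one chart, with errors $O(\kappa^2)$ in their values and radii. By (2.1), computing in the Euclidean metric,
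$$\Big|\int T:\nabla X\Big|\le C\kappa\Big(\int|X|^2d\mu\Big)^{1/2}+C\kappa^2\|X\|_{C^1}\qquad(X\in C_c^1).\tag{2.3}$$
*Testing with $X$* means applying (2.3).

**Lemma 1.** Consider blown-up balls with $\kappa_j\to0$, and let $\mu,A,Q,T$ denote the limit measures.

(a) If $Q=0$ and $A\xi=0$ for a constant vector $\xi$, then $\partial_\xi\mu=0$.

(b) If $\mu$ is supported in an affine plane $L$ with normal projection $\Pi^\perp$, then $T\Pi^\perp=0$. If $\dim L=n$, then $Q=0$, $A=\frac12\mu\Pi^\perp$, and $\mu=\theta\mathcal H^n|_L$ with $\theta$ constant.

(c) Suppose moreover that $\theta>0$, and let $B$ be an open subball meeting $L$. For large $j$, every $n$-plane $L'$ satisfies
$$\sup_{L\cap B}\operatorname{dist}(\cdot,L')^2\le C_{B,\theta}\int_B\big(\operatorname{dist}(\cdot,L)^2+\operatorname{dist}(\cdot,L')^2\big)d\mu_j.$$

*Proof.* We have $\operatorname{div}T=0$. In (a), $T\xi=\mu\xi$, which gives the claim.

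For (b), test with $\varphi z_a\xi$, where $z_a$ is a coordinate normal to $L$ and $\varphi,\xi$ are arbitrary. This gives $T\Pi^\perp=0$, that is, $A\Pi^\perp=\frac12\mu\Pi^\perp$. In codimension two, the normal trace of $A$ then exhausts $\mu=\operatorname{tr}A+Q$. Now apply (a).

For (c), $\operatorname{dist}(\cdot,L')$ restricted to $L$ is the norm of an affine map $a$. If $\pi$ is the projection onto $L$, then $|a\circ\pi|\le\operatorname{dist}(\cdot,L)+\operatorname{dist}(\cdot,L')$. The quadratic forms $\int_B|a\circ\pi|^2d\mu_j$ on affine maps are uniformly positive definite for large $j$. ∎

## 3. The linearization

Write $x=(y,z)\in\mathbb R^n\times\mathbb R^2$ and $L=\{z=0\}$. Define the *tilt* $\tau_j=|\nabla_yu_j|^2+Q_j$, which we also regard as a measure. The trace of $T_j$ over the $z$-directions is $2\tau_j$.

**Proposition 2.** Consider blown-up balls $B_R$ with $\mu_j\rightharpoonup\theta\mathcal H^n|_L$ and $\theta>0$. Suppose $\delta_j\to0$, $\kappa_j=o(\delta_j)$, and
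$$\limsup_j\delta_j^{-2}\int_K|z|^2d\mu_j\le C_0\qquad\text{for every compact }K\subset B_R.$$
Along a subsequence there are a harmonic $\ell:L\cap B_R\to\mathbb R^2$, a subharmonic $v\ge0$ on $L\cap B_R$, and a harmonic $h:B_R\setminus L\to\mathbb R^d$ with the following properties.

(i) The measures $\delta_j^{-2}\tau_j$ converge to a Radon measure $\tau$.

(ii) If $x_j\to y\in L$ and $\overline{B_s(y)}\subset B_R$, then $\delta_j^{-1}\beta_j(x_j,s)\to\bar\beta(y,s)$, where
$$s^m\bar\beta(y,s)^2=\min_{a\text{ affine}}\int_{L\cap B_s(y)}\big(v^2+\theta|\ell-a|^2\big)+\int_{B_s(y)}|z|^2|\nabla h|^2\le C_0.$$

(iii) We have $\bar\beta(y,s)\ge c_mv(y)/s$. For $0<\rho\le\frac14$,
$$\bar\beta(y,\rho s)\le C_m\rho\,\bar\beta(y,s)+C_{m,\rho}\,s^{-1}\sup_{L\cap B_s(y)}v.\tag{3.1}$$

(iv) If $\tau=0$, then $\bar\beta(0,s)^2=\sum_{k\ge-1}b_ks^{2k}$ with all $b_k\ge0$.

*Proof.* We often drop $j$. For fields bounded in $C^1$ with fixed compact support, (2.3) gives $\int T:\nabla X=o(\delta)$. If also $|X|\le C(|z|+\delta)$, it gives $o(\delta^2)$.

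In this proof $r=|z|$ and $\psi=\psi(y)$ is a test function. Put $\chi_s=\chi(r/s)$, where $\chi$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

**Step 1: the tilt.** Test with $\varphi^2z$, where $\varphi$ is a smooth radial cutoff, so that $|\nabla_z\varphi|\le C|z|$. We get
$$2\int\varphi^2\tau_j\le C\int\varphi|\nabla_yu|\,|z|\,|\nabla u|+C\int_{\operatorname{spt}\varphi}|z|^2e+o(\delta^2).$$
Absorbing the first term gives $\int\varphi^2\tau_j\le C\delta^2$, which proves (i).

**Step 2: the exterior field.** Since the energy concentrates, the rescaled parameters $\varepsilon_j$ tend to zero. By (2.2), $e\le C\delta^2$ on cylinders of fixed size around any compact subset of $B_R\setminus L$. There (R3) gives $Q=o(\delta^2)$ and $\|\Delta u\|_{L^2}=o(\delta)$. So, for suitable constants $c_j$, the maps $(u_j-c_j)/\delta_j$ converge in $C^1_{\rm loc}(B_R\setminus L)$ to a harmonic $h$. Moreover,
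$$|z|\nabla h\in L^2(B_R),\qquad\nabla_yh\in L^2_{\rm loc}(B_R).$$
Hardy's inequality $\int_0^s|h|^2r\,dr\le s^2|h(s)|^2+\int_0^sr^3|\partial_rh|^2dr$ shows that $h\in L^2_{\rm loc}(B_R)$.

If a test function $\varphi$ vanishes on $L$, then $\Delta(\chi_s\varphi)$ is bounded in $L^2$ and its support shrinks to $L$. Hence
$$\int h\,\Delta\varphi=\lim_{s\to0}\int h\,\Delta(\chi_s\varphi)=0.\tag{3.2}$$
Apply this to the difference between any test function and its average over rotations about $L$. It follows that $h$ minus its rotational average is harmonic across $L$. In particular, the angular component of $\nabla h$ is locally bounded in $B_R$.

**Step 3: the center of mass.** By Cauchy–Schwarz and Steps 1–2, we may assume
$$\delta^{-1}z\,\mu_j\rightharpoonup\theta\ell\,\mathcal H^n|_L,\qquad\delta^{-1}T_{y_iz_a}\rightharpoonup J_{ia},$$
where $\ell\in L^2$ and the $J_{ia}$ are measures on $L$. Testing with $\psi\chi_sz_a\partial_{y_i}$ gives $J_{ia}=\theta\partial_i\ell_a$. Testing with $\psi\chi_s\partial_{z_a}$ gives $\sum_i\partial_iJ_{ia}=0$. Thus $\ell$ is harmonic.

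When $\delta^{-2}f_j$ is locally bounded in $L^1$, write $[f]$ for the restriction to $L$ of its subsequential limit measure. Then
$$\int\psi\,d[f]=\lim_{s\to0}\lim_{j\to\infty}\delta^{-2}\int\psi\chi_sf_j,\qquad[\,|z|f\,]=0.$$
Introduce the vector fields $Z=(0,z-\delta\ell(y))$ and $D_i=\partial_{y_i}+\delta\,\partial_i\ell\cdot\nabla_z$, so that $D_iZ=0$. Define nonnegative measures on $L$ by
$$w=[\,|Z|^2e\,],\qquad\tau_0=\Big[\sum_i|D_iu|^2+Q\Big].$$
Expand the squares, using $\delta^{-1}Z\mu_j\rightharpoonup0$, $J=\theta\nabla\ell$ and Lemma 1(b). For smooth $a=a(y)$ this gives
$$[\,|z-\delta a|^2e\,]=w+\theta|\ell-a|^2,\qquad\tau|_L=\tau_0+\tfrac\theta2|\nabla\ell|^2.\tag{3.3}$$

**Step 4: the variance controls the neck.** For $X=\chi_s(\psi z-\frac12r^2\nabla\psi)$, the mixed terms cancel and
$$\begin{aligned}T:\nabla X={}&\chi_s\big(2\psi\tau_j-\tfrac12r^2e\,\Delta\psi+r^2A:\nabla^2\psi\big)\\&+\partial_r\chi_s\big(\psi r(e-2|\partial_ru|^2)+r^2\partial_ru\cdot\partial_{\nabla\psi}u\big).\end{aligned}$$
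Integrate, divide by $\delta^2$, let $j\to\infty$, and then let $s\to0$. The term $r^2A:\nabla^2\psi=O(r^2\tau_j)$ disappears. By Step 2, only the squared radial derivative survives in the second line. Using (3.3) and $\Delta|\ell|^2=2|\nabla\ell|^2$, we obtain
$$\frac12\int\Delta\psi\,dw=2\int\psi\,d\tau_0+\lim_{s\to0}\int\psi\,r|\partial_r\chi_s|\,|\partial_rh|^2.\tag{3.4}$$
Thus $\Delta w\ge4\tau_0\ge0$, and $w$ is a locally bounded subharmonic function.

Let $\varphi$ be any test function and $\psi=\varphi|_L$. By (3.2),
$$\langle\Delta h,\varphi\rangle=\langle\Delta h,\psi\chi_s\rangle=-\lim_{s\to0}\int\psi\,\partial_r\chi_s\,\partial_rh.$$
Let $\zeta\ge0$ be a test function on $L$ with $\zeta\ge1$ on $\operatorname{spt}\psi$. Cauchy–Schwarz and (3.4) give
$$|\langle\Delta h,\varphi\rangle|^2\le\pi\|\psi\|_{L^2(L)}^2\int w\,\Delta\zeta.\tag{3.5}$$
Hence $\Delta h=b\,\mathcal H^n|_L$ with $b\in L^2_{\rm loc}$.

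**Step 5: $v=\sqrt w$ is subharmonic.** Since $D_i|Z|^2=0$,
$$T(\nabla|Z|^2,D_i)=-4D_iu\cdot\partial_Zu+O\big(\delta|Z|\,|D_iu|\,|\nabla u|\big).$$
Also,
$$T:\nabla(|Z|^2Z)=2|Z|^2\tau_j+2|Z|^2e-4|\partial_Zu|^2+O(\delta|Z|^2e).$$
Test with $\psi\chi_s|Z|^2D_i$ and with $\psi\chi_s|Z|^2Z$, and take the same double limit. After $j\to\infty$, the terms containing $\nabla\chi_s$ are bounded by the integral of $C(|z||\nabla_yh||\nabla h|+|z|^2|\nabla h|^2)$ over a tube of radius $2s$. They vanish as $s\to0$. We obtain
$$[D_iu\cdot\partial_Zu]=-\tfrac14\partial_iw,\qquad[\,|\partial_Zu|^2]=\tfrac12w.\tag{3.6}$$
Therefore, for every constant $Y\in\mathbb R^n$,
$$0\le\Big[\sum_i|2D_iu+Y_i\partial_Zu|^2\Big]\le\Delta w-Y\cdot\nabla w+\tfrac12|Y|^2w.$$
The right side remains nonnegative if we mollify $w$ and add a positive constant. Minimizing pointwise in $Y$ then gives $\Delta w\ge|\nabla w|^2/(2w)$, which says $\Delta\sqrt w\ge0$. Removing the regularization proves the claim.

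**Step 6: conclusion.** By Lemma 1(c), the best planes for $B_s(x_j)$ are graphs of $\delta_ja_j$ with bounded affine $a_j$. Step 2 and (3.3) now give (ii), because the limit measures do not charge $\partial B_s(y)$. The first assertion in (iii) is the mean value inequality.

To prove (3.1), scale to $s=1$ and $y=0$. By (3.5), $\|b\|_{L^2(L\cap B_{1/2})}\le C\sup_{L\cap B_1}v$. Let $h_2$ be the Newtonian potential of $b\,\mathcal H^n|_{L\cap B_{1/2}}$. Then
$$|z||\nabla h_2(y,z)|\le C\int_{L\cap B_{1/2}}\frac{|z|\,|b(y')|}{(|y-y'|^2+|z|^2)^{(n+1)/2}}\,dy'.$$
The right side is a Poisson integral, so $\||z|\nabla h_2\|_{L^2(B_1)}\le C\sup v$. The function $h_1=h-h_2$ is harmonic on $B_{1/2}$, so
$$\sup_{B_{1/4}}|\nabla h_1|\le C\|\nabla h_1\|_{L^{1/2}(B_{1/2})}\le C\||z|\nabla h_1\|_{L^2(B_{1/2})}.$$
Thus $h_1$ contributes at most $C\rho(\bar\beta(0,1)+\sup v)$ to $\bar\beta(0,\rho)$. By Taylor's theorem, $\ell$ contributes at most $C\rho\bar\beta(0,1)$. The terms $v$ and $h_2$ contribute at most $C_\rho\sup v$. This proves (3.1).

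Finally, suppose $\tau=0$. Then $\nabla_yh=0$, and (3.3) gives $\nabla\ell=0$ and $\tau_0=0$. By (3.6) and Cauchy–Schwarz, $w$ is constant. By (3.5), $b=0$. So $h=h(z)$ is harmonic on a disc, and its Fourier expansion gives (iv). ∎

## 4. Proof of Theorem A

Pass to a subsequence, and let $A$ be the limit of the matrix measures $du_j^{\,T}du_j\,dx$, so that $\mu=\operatorname{tr}A$. The triple $(u,A,\mu)$ satisfies $\operatorname{div}T=0$, the monotonicity formula, and $\Theta\le C$. After decreasing $c_0$, it satisfies (2.2), with smooth convergence on the smaller ball.

The proofs of Lemma 1 and Proposition 2 use only these properties. They therefore apply to this triple, with $Q=\omega=0$ and with $\partial_\xi u\cdot\partial_{\xi'}u\,dx$ read as $A(\xi,\xi')$.

Let $\Theta(x)=\lim_{r\to0}\Theta(x,r)$ and $\Sigma=\{\Theta>0\}$. Off $\Sigma$ the convergence is smooth. On $\Sigma$ we have $\Theta(x,r)\ge c_0$.

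Call $(x,r)$ *$\eta$-pinched* if $x\in\Sigma\cap B_1$, $r\le\eta^2$, and
$$|\Theta(x,s)-\Theta(x)|\le\eta\qquad\text{for all }s\le r/\eta.$$
Blow-ups of $\eta_j$-pinched balls, with $\eta_j\to0$, subconverge on all of $\mathbb R^m$. By the monotonicity formula, each limit $x'$ of $\eta_j$-pinched points is a *vertex*. This means that $x'\in\operatorname{spt}\mu$, that $A(x)(x-x')=0$, and that $\mu$ is homogeneous of degree $n$ about $x'$. We will use the following cone-splitting fact.

**(CS)** If $0$ is a vertex and $A$ vanishes on a linear $n$-plane $L$ in a neighborhood of $0$, then $\mu=\theta\mathcal H^n|_L$.

Indeed, Lemma 1(a) and homogeneity give $\mu=\mathcal H^n\otimes\bar\mu$. Here $\bar\mu$ is a dilation-invariant Radon measure on $\mathbb R^2$, hence a Dirac mass.

Fix $\sigma\in(0,1)$ and define
$$\tilde\beta(x,r)=\big(\beta(x,r)^2+r^{2-\sigma}\big)^{1/2},\qquad\Phi(x,r)=r^{1-\sigma}\tilde\beta(x,r),\qquad\mathfrak w(x,r)=r^{n-1+\sigma}\tilde\beta(x,r).$$
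The added power of $r$ ensures that $\kappa=r=o(\tilde\beta)$ as $r\to0$.

The next lemma is a three-circles argument.

**Lemma 3.** There is $\eta_1>0$ with the following property. Suppose $(x,r)$ is $\eta_1$-pinched and $\Phi(x,r)\ge\max\{\Phi(x,r/2),\Phi(x,2r)\}$. Then for every linear $n$-plane $L'$,
$$r^{-n}\int_{B_{2r}(x)}\operatorname{tr}_{L'}A\ge\eta_1\tilde\beta(x,r)^2.$$

*Proof.* Take counterexamples $(x_j,r_j,L_j')$ with $\eta_1\to0$, blow up by $1/r_j$, and put $\delta_j=\tilde\beta(x_j,2r_j)$. The tilt relative to $L_j'$ is $o(\delta_j^2)$ on $B_2$. By (CS), the limit measure is carried by a plane through $0$, and $\delta_j\to0$.

Let $L_j$ be the best plane for $B_2$. By Proposition 2(i), the matrix $A_j(B_1)$ has trace $O(\delta_j^2)$ on $L_j$, as it does on $L_j'$. This matrix converges to a positive multiple of $\Pi^\perp$. So the angle between $L_j$ and $L_j'$ is $O(\delta_j)$.

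We may therefore apply Proposition 2 relative to a plane parallel to $L_j'$, and then $\tau=0$. By part (iv), for $0<s<2$,
$$G(s):=\lim_j\frac{s^{2-2\sigma}\tilde\beta(x_j,sr_j)^2}{\delta_j^2}=cs^{4-3\sigma}+\sum_{k\ge-1}b_ks^{2k+2-2\sigma},\qquad c,b_k\ge0.$$
The hypothesis gives $G(1)\ge G(1/2)$ and $G(1)\ge2^{2-2\sigma}$. Inclusion of balls gives $G(2^-)\le2^{2-2\sigma}$. But $G\not\equiv0$ and all the exponents are nonzero, so $G$ is strictly convex in $\log s$. This is a contradiction. ∎

**Lemma 4.** There is $\eta>0$ with the following property. Let $x\in Y\subset B_{r/2}(x)$, and suppose $(x',r)$ is $\eta$-pinched for every $x'\in Y$. Then $Y$ is covered by countably many balls $B_{r_i/2}(x_i)$, with $x_i\in Y$ and $r_i\le r/4$, such that
$$\sum_i\mathfrak w(x_i,r_i)\le\tfrac12\mathfrak w(x,r).$$
Moreover, for each $i$,
$$r_i\ge\eta r\qquad\text{or}\qquad\tilde\beta(x_i,s)\le C_m\tilde\beta(x_i,r_i)\ \text{ for all }s\in[r_i,r/4].\tag{4.1}$$

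*Proof.* Take counterexamples $Y_j$ with $\eta_j\to0$. Blow up and measure radii in units of the parent radius, keeping the value $\tilde\beta$ attached to each ball. The parent ball then has weight $\delta_j=\tilde\beta_j(0,1)$. We construct the cover for large $j$ along a subsequence.

Suppose first that $\delta_j\ge c>0$. The limit points of $Y_j$ are vertices, and $A$ annihilates their differences. By (CS) they lie in an $(n-1)$-plane, since otherwise $\delta_j\to0$. For fixed $\rho$ and large $j$, we can therefore cover $Y_j$ using $C\rho^{1-n}$ balls with $r_i=\rho$. Their total weight is at most $C\rho^\sigma$, which is below $c/2$ for small $\rho$.

Now suppose $\delta_j\to0$. Apply Proposition 2 on $B_1$, relative to the best planes. The normalized numbers $\tilde\beta_j/\delta_j$ converge to
$$\hat\beta(y,s)=\big(\bar\beta(y,s)^2+cs^{2-\sigma}\big)^{1/2},\qquad0\le c\le1.$$
Fix a small $\lambda>0$. Let $Y_j^+$ be the set of $x'\in Y_j$ such that $\Phi_j(x',s)\ge\delta_j/\lambda$ for some dyadic $s\le\frac14$.

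*Covering $Y_j^+$.* Since $\Phi_j(x',s)\to0$ as $s\to0$, some dyadic $s(x')\le\frac14$ maximizes it. Since $\Phi_j(x',s)\le Cs^{-m}\delta_j$, we have $s(x')\le2^{-10}$ if $\lambda$ is small. Lemma 3 applies at $s=s(x')$ and gives
$$\mathfrak w_j(x',s)=\frac{s^n\tilde\beta_j(x',s)^2}{\Phi_j(x',s)}\le\frac{C\lambda}{\delta_j}\,\tau_j(B_{2s}(x')).$$
Here the change to normal coordinates at $x'$ adds to the normalized tilt at most a constant times the squared original radius. This is $o(\tilde\beta_j(x',s)^2)$ and has been absorbed.

Choose disjoint balls $B_{2s_i}(x_i)$, with $s_i=s(x_i)$, whose fivefold enlargements cover $Y_j^+$. Put $r_i=32s_i$. By maximality, $\tilde\beta_j(x_i,s)\le\tilde\beta_j(x_i,s_i)$ for dyadic $s\in[s_i,\frac14]$. Also $\tilde\beta_j(x_i,s_i)\le C_m\tilde\beta_j(x_i,r_i)$. So the second alternative of (4.1) holds, and the total weight is at most
$$C\lambda\delta_j^{-1}\tau_j(B_{3/4})\le C\lambda\delta_j.$$

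*Covering the rest.* The sets $Y_j\setminus Y_j^+$ subconverge in Hausdorff distance to a compact, possibly empty, set $K\subset L\cap\overline B_{1/2}$. For $y\in K$ we have $\hat\beta(y,s)=O(s^{\sigma-1})$. Hence $v(y)=0$ by Proposition 2(iii).

Consider the Radon measure $\mathfrak n=\Delta v+\mathcal H^n$ on $L\cap B_1$. We claim that
$$\liminf_{s\to0}\frac{s^{n-1+\sigma}\hat\beta(y,20s)}{\mathfrak n(B_s(y))}=0\qquad(y\in K).\tag{4.2}$$
Suppose this fails at $y$, and suppose $\hat\beta(y,s)=O(s^q)$ for some $q>-1$. Then $\mathfrak n(B_s(y))=O(s^{n-1+\sigma+q})$. Since $v\ge0$ is subharmonic and $v(y)=0$, Jensen's formula gives
$$\sup_{L\cap B_s(y)}v\le C\int_0^{2s}(\Delta v)(B_{s'}(y))\,(s')^{1-n}ds'=O(s^{1+q+\sigma}).$$
Put $q'=\min(q+\sigma,1-\sigma/2)$. Iterating (3.1), with $\rho$ chosen so that $C_m\rho\le\frac12\rho^{q'}$, gives $\hat\beta(y,s)=O(s^{q'})$. Starting from $q=\sigma-1$, we reach $q=1-\sigma/2$ after finitely many steps. Then $\mathfrak n(B_s(y))=O(s^{n+\sigma/2})$, which contradicts $\mathfrak n\ge\mathcal H^n|_L$. This proves (4.2).

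By compactness and Vitali's lemma, there are finitely many disjoint balls $B_s(y)$, with $y\in K$ and $s<\frac1{100}$, for which the ratio in (4.2) is below $\lambda$ and whose triples cover $K$. For large $j$ the triples cover $Y_j\setminus Y_j^+$.

In each triple choose $x_i\in Y_j$, and put $r_i=14s$. Then $B_{3s}(y)\subset B_{r_i/2}(x_i)$ and $B_{r_i}(x_i)\subset B_{20s}(y)$. The first alternative of (4.1) holds for large $j$, and the total weight is at most $C\lambda\,\mathfrak n(B_{3/4})\,\delta_j$.

The constants do not depend on $\lambda$. For small $\lambda$, the two families together have weight at most $\delta_j/2$, a contradiction. ∎

**Proof of Theorem A.** The set $\Sigma\cap B_1$ is a countable union of sets $Y$ as in Lemma 4. Fix one. Apply the lemma to $Y$, then to each $Y\cap B_{r_i/2}(x_i)$, and so on. This produces a tree of balls of finite total weight.

Call a ball $B_r(x)$ of the tree *bad* if $\tilde\beta(x,r)>r^\alpha$. Then $\sum_{\rm bad}r^{n-1+\sigma+\alpha}<\infty$. So $\mathcal H^{n-1+\sigma+\alpha}$-almost every $\xi\in Y$ lies in only finitely many bad balls.

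For such $\xi$, choose a branch $(x_k,r_k)$ with $\xi\in B_{r_k/2}(x_k)$ for all $k$. Eventually $\tilde\beta(x_k,r_k)\le r_k^\alpha$. Let $r_{k+1}/2\le s\le r_k/2$. If $s\ge r_k/8$ or $r_{k+1}\ge\eta r_k$, compare $B_s(\xi)$ with $B_{r_k}(x_k)$. Otherwise compare it with $B_{2s}(x_{k+1})$ and use (4.1). In both cases $\beta(\xi,s)\le Cs^\alpha$.

Since $\sigma$ is arbitrary, the set $E'_\alpha$ of points of $\Sigma$ where $\beta(x,r)$ is not $O(r^\alpha)$ has dimension at most $m-3+\alpha$. Put $E_\alpha=\bigcap_{\alpha<\alpha'<1}E'_{\alpha'}$.

Let $x\in\Sigma\setminus E_\alpha$, so that $\beta(x,r)=O(r^{\alpha'})$ for some $\alpha'>\alpha$. Every blow-up limit at $x$ is a plane of positive multiplicity. By Lemma 1(c) and compactness, the best planes at consecutive dyadic scales differ by $O(r^{\alpha'})$ after rescaling. Summing over scales, they converge at this rate to a plane $L_x$ through $x$. The multiplicity is determined by $\Theta(x)$. This proves part 2.

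For part 1, blow up $B_r(x)$, let $z$ be normal to the best plane, and put $\delta=r^{\alpha'}$. Then
$$\int_{B_1}|\nabla u|\le\Big(\int_{B_1}(|z|^2+\delta^2)\,d\mu\Big)^{1/2}\Big(\int_{B_1}\frac{dx}{|z|^2+\delta^2}\Big)^{1/2}\le C\delta|\log\delta|^{1/2}\le Cr^\alpha.$$
Poincaré's inequality and summation over dyadic scales finish the proof. ∎

## 5. Summability over scales and proof of Theorem B

Return to a solution at a fixed time. Fix $p\in(0,1]$ and a small dyadic $r_0$. Sums over $r$ run over dyadic $r\le r_0$. Fubini's theorem, (R1) and Hölder's inequality give
$$\int_{B_4}\kappa(x,r)^p\,d\mu\le Cr^{p/2}\Omega\qquad(r\le1).\tag{5.1}$$

With $d_x=\operatorname{dist}(x,\cdot)$, put
$$V(x,r)=r^{-n}\int_{B_{2r}(x)}\big(Q+r^{-2}d_x^2|\partial_{\nabla d_x}u|^2\big),\qquad\mathcal V(x,r)=r^{-n}\int_{B_r(x)}V(\cdot,r)\,d\mu.$$
Let $\zeta(s)=(9-s^2)_+^2$ and $\Psi(r)=r^{-n}\int\zeta(d_x/r)\,d\mu$. Testing with $\zeta(d_x/r)\,d_x\nabla d_x$ gives
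$$r\Psi'(r)=2r^{-n}\int\Big(\zeta Q-\zeta'\,\frac{d_x}r|\partial_{\nabla d_x}u|^2\Big)+O(\kappa(x,3r))\ge cV(x,r)-C\kappa(x,3r).$$
Integrate against $dr/r$ and $d\mu$. Since $0\le\Psi\le C$, (5.1) and Fubini's theorem yield
$$\sum_r\int_{B_3}\mathcal V(x,2r)\,d\mu\le C\Omega.\tag{5.2}$$

Call $B_r(x)$ *heavy* if $\Theta(x,r)\ge8^{-n}c_0/2$. Put $F(x,r)=\beta(x,r)^p$ for heavy balls, and $F(x,r)=0$ otherwise.

**Lemma 5.** There is a dyadic $\rho=\rho(m,p)<\frac1{100}$ such that, for every $\eta>0$, $x\in B_3$ and $r\le r_0$,
$$\begin{aligned}F(x,\rho r)\le{}&\tfrac14F(x,r)+\eta\sum_{k\ge1}2^{-kp/2}\,r^{-n}\int_{B_r(x)}F(\cdot,2^{-k}r)\,d\mu\\&+C_\eta\big(\mathcal V(x,2r)+\kappa(x,2r)^p\big).\end{aligned}$$

*Proof.* Suppose this fails with $C_\eta=j$, and blow up by $1/r_j$. Since $F$ is bounded, $\mathcal V_j\to0$ and $\kappa_j\to0$. The ball of radius $\rho$ is heavy, so the limit $\mu$ charges $\overline B_\rho$.

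In the limit, on $B_2$, we have $Q=0$ and $A(x)(x-x')=0$ for every $x'\in\operatorname{spt}\mu$. So $A$ annihilates the directions of the affine hull $L$ of $\operatorname{spt}\mu$. By Lemma 1(b), $T$ is $\mu$ times the projection onto those directions. Taking traces gives $\dim L=n$. Thus $\mu=\theta\mathcal H^n|_L$ with $\theta>0$, and $\delta_j:=\beta_j(x_j,1)\to0$.

Since $F_j(x_j,\rho)\le C_\rho\delta_j^p$, we have $\kappa_j=o(\delta_j)$. Move the origin to the point of the best plane nearest to $x_j$, so that $|x_j|\le2\rho$ for large $j$. Apply Proposition 2 with $R=\frac12$ and $C_0=1$.

By (2.2), a ball of fixed radius $s$ whose center converges to a point at distance less than $s/4$ from $L$ is eventually heavy. Hence $F_j(x_j,1)=\delta_j^p$. Now use Proposition 2(ii)–(iii) and Fatou's lemma for weakly converging measures. For dyadic $s\le\frac18$,
$$c\,\theta s^{-p}\int_{L\cap B_{1/4}}v^p\le\liminf_j\delta_j^{-p}\int_{B_1(x_j)}F_j(\cdot,s)\,d\mu_j\le C_\rho\eta^{-1}s^{-p/2}.$$
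Letting $s\to0$ shows that $v=0$ on $L\cap B_{1/4}$. Then (3.1) gives
$$\limsup_j\delta_j^{-1}\beta_j(x_j,\rho)\le C_m\bar\beta(0,4\rho)\le C_m'\rho.$$
If $(C_m'\rho)^p<\frac14$, this contradicts $F_j(x_j,\rho)>\frac14\delta_j^p$. ∎

Let $0\le\varphi\le1$ be a Lipschitz cutoff supported in $B_3$ and equal to $1$ on $B_2$. Put $I(r)=\int\varphi F(\cdot,r)\,d\mu$, so that $I\le C$. Integrating Lemma 5 gives
$$I(\rho r)\le\tfrac14I(r)+C\eta\sum_{k\ge1}2^{-kp/2}I(2^{-k}r)+\mathcal E(r).$$
Moving the cutoff inside the average costs $O(r)$. So (5.1) and (5.2) give $\sum_r\mathcal E(r)\le C_\eta\Omega$.

For $0<\gamma\le p/4$, the sum $S=\sum_rr^\gamma I(r)$ is finite. Multiplying by $r^\gamma$ and summing gives
$$S\le\tfrac14S+C\eta\sum_{k\ge1}2^{-kp/4}\,S+C_\eta\Omega.$$
Choose $\eta$ small, absorb, and let $\gamma\to0$. We conclude that
$$\sum_r\int_{B_2}F(x,r)\,d\mu(x)\le C\Omega.\tag{5.3}$$

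**Proposition 6.** For each $p\in(0,1]$, the regular part of $B_1$ at time $t$ is covered by balls $B_{r_i}(x_i)$ such that $u$ is smooth on $P_{2r_i}(x_i,t)$ and
$$a_i:=2r_i\sup_{P_{2r_i}(x_i,t)}\sqrt e\le1,\qquad\sum_i\big(a_i+\kappa(x_i,2r_i)\big)^pr_i^n\le C\Omega.$$

*Proof.* For a regular point $x$, let $r(x)$ be the largest dyadic $r\le r_0/16$ with $\Theta(x,r)+\kappa(x,r)^2\le c_0$. In each level set $\{r(x)=r\}$ choose a maximal $cr$-separated set of points $x_i$, and put $r_i=cr$. By (2.2), $a_i\le1$ if $c\le\frac1{64}$ is small enough.

The top level contributes at most $C\Omega$. At any other level,
$$\Theta(x_i,2r)+\kappa(x_i,2r)^2>c_0.$$
By bounded overlap, that level has at most $C\Omega r^{-n}$ centers, and $\sum_i\kappa(x_i,16r)^2r^n\le Cr\Omega$. By Hölder's inequality, $\sum_i\kappa(x_i,16r)^pr^n\le Cr^{p/2}\Omega$. In view of (5.3), it remains to prove
$$a_i^p\le C\mathcal R_i,\qquad\mathcal R_i=r^{-n}\int_{B_{2r}(x_i)}F(\cdot,16r)\,d\mu+\kappa(x_i,16r)^p.$$

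Suppose $\mathcal R_i/a_i^p\to0$ along a sequence of examples. Then $\kappa(x_i,16r)\to0$, so eventually $\Theta(x_i,2r)\ge c_0/2$. All balls in the integral are therefore heavy. They contain $B_{8r}(x_i)$, so $\beta(x_i,8r)^p\le C\mathcal R_i\to0$.

Blow up by $1/r$. By Lemma 1, the measures converge on $B_8$ to $\theta\mathcal H^n|_L$, where $\theta>0$ and $L$ is the limit of the best planes. By (2.2), $e$ is bounded on $B_{1/4}$, so $L$ misses this ball. Hence $\Theta(x_i,r/8)\le C\beta(x_i,8r)^2$. Now (2.2) at radius $r/8$ gives $a_i^p\le C\mathcal R_i$, a contradiction. ∎

**Proof of Theorem B.** If $\varepsilon=0$, (R3) gives $\int_{B_{r_i}(x_i)}|\nabla^ku|^{2/k}\le Ca_i^{2/k}r_i^n$. For any $\varepsilon$, (R3) gives $|\Delta u|\le|u_t|+Ca_ir_i^{-2}$ on $B_{3r_i/2}(x_i)$. The elliptic $L^2$ estimate then yields
$$\int_{B_{r_i}(x_i)}|\nabla^2u|\le C\big(a_i+\kappa(x_i,2r_i)\big)r_i^n.$$
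Sum these estimates using Proposition 6, with $p=2/k$ and $p=1$ respectively. Then integrate in time, using $\int_{-1}^0\Omega\,dt\le C$. ∎

## 6. Proof of Theorem C

**Proposition 7.** Consider blown-up balls $B_8$ with $\kappa_j\to0$ and $\mu_j\rightharpoonup\theta\mathcal H^n|_L$, where $\theta>0$ and $L=\{z=0\}$. Along a subsequence there are points $y_j$ such that the maps $f_j=u_j(y_j,\cdot)$ on $D=\{|z|<\frac12\}$ have a bubble decomposition of energy $\theta$.

*Proof.* **Choice of slice.** By Lemma 1, $\tau_j\to0$ in $L^1_{\rm loc}$. By (2.2), $e_j\to0$ locally uniformly off $L$.

Let $\chi\in C_c^\infty(D)$ be a nonnegative cutoff equal to $1$ near $0$, and put $E_j(y)=\int\chi(z)e_j(y,z)\,dz$. Testing with tangential fields $\chi(z)Y(y)$ gives
$$\Big|\int E_j\operatorname{div}Y\Big|\le o(1)\|Y\|_{C^1}.$$
Allard's strong constancy lemma [A2] states that nonnegative, $L^1$-bounded functions with this property are asymptotically constant in $L^1_{\rm loc}$. Hence $E_j\to\theta$ in $L^1_{\rm loc}$.

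Apply Proposition 6 to $u_j$ with $p=\frac12$. By Chebyshev's inequality and the weak $L^1$ maximal inequality, we can choose $|y_j|<\frac12$ such that:

- (a) the slice $\{y_j\}\times D$ misses the singular set, and $\sum a_i^{1/2}\le C$, summing over the balls that meet the slice;
- (b) $\sup_{s\le1}s^{-n}(\tau_j+\omega_j)(\{|y-y_j|<s,\ |z|<1\})\to0$;
- (c) $\int_De_j(y_j,z)\,dz\to\theta$.

Let $\varrho_j(z)$ be the supremum of the radii $r\le1$ such that $u_j$ is smooth with $e_j\le r^{-2}$ on the cylinder $P_r$ based at $(y_j,z)$. These functions are uniformly Lipschitz, and $\varrho_j\ge r_i$ on $B_{r_i}(x_i)$. Thus (a) gives
$$\int_De_j^{1/4}\varrho_j^{-3/2}\,dz\le C,\qquad\|\nabla f_j\|_{L^{2,1/2}(D)}\le C.\tag{6.1}$$
For the second bound, apply the triangle inequality in the Lorentz space $L^{4,1}$ to $|\nabla f_j|^{1/2}\le C\sum(a_i/r_i)^{1/2}1_{B_{r_i}(x_i)}$.

**Bubbles.** Call $z_j\in D$ a *bubble sequence* if $\liminf(\varrho_j^2e_j)(z_j)>0$. Then $z_j\to0$ and $\lambda_j:=\varrho_j(z_j)\to0$. Blow up by $1/\lambda_j$ at $(y_j,z_j)$.

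By (b), Lemma 1(a) and (R1), the measures subconverge to $\mathcal H^n\otimes\bar\mu$ with $\bar\mu(\mathbb R^2)<\infty$. The rescaled $\varrho_j$ subconverge locally uniformly to a function $\bar\varrho$ with $\bar\varrho(0)=1$. By (2.2), $\bar\varrho$ vanishes only at atoms of $\bar\mu$ of definite mass, so it has finitely many zeros. Near every other point of the slice, (R3) and (b) give $C^1$ subconvergence, up to additive constants, to a finite-energy map $\phi$ independent of $y$.

The rescaled parameters $\varepsilon_j/\lambda_j$ tend to zero. Otherwise, along a subsequence, the rescaled $e_j$ are locally bounded everywhere and $\sqrt{Q_j}$ is locally uniformly Lipschitz. By (b), $Q_j\to0$ locally uniformly. Then $\phi$ is an entire harmonic function of finite energy, hence constant. This contradicts the choice of $z_j$.

So no additive constants are needed, and (R3) gives $Q_j\to0$ locally uniformly on $\{\bar\varrho>0\}$. There $(\partial_t-\Delta)u_j$ is locally bounded and normal to $N$ at the point nearest to $u_j$. Also $\partial_tu_j\to0$ in $L^2_{\rm loc}$. Therefore $\phi$ is a nonconstant harmonic map into $N$. By [SU], it extends smoothly to $S^2$ and has energy at least $c(N)>0$.

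Call two bubble sequences *independent* if
$$\frac{\lambda_j}{\lambda_j'}+\frac{\lambda_j'}{\lambda_j}+\frac{|z_j-z_j'|}{\lambda_j}\to\infty.$$
For pairwise independent sequences $z_j^k$, with limits $\phi_k$, put
$$G_j^k(R)=\{z:\ |z-z_j^k|\le R\lambda_j^k,\ \varrho_j(z)\ge\lambda_j^k/R\}.$$
On this set $\varrho_j\le CR\lambda_j^k$. So for fixed $R\ge1$ the sets are eventually disjoint. The convergence above gives
$$\int_{G_j^k(R)}e_j\to\int|\nabla\phi_k|^2\qquad\text{as }j\to\infty\text{ and then }R\to\infty.\tag{6.2}$$
By (c), the number of pairwise independent sequences is bounded. After passing to a subsequence, we may choose a family $k=1,\dots,K$ that cannot be enlarged along any further subsequence.

**Necks.** Put $\mathcal N_j(R)=D\setminus\bigcup_kG_j^k(R)$. Then
$$\lim_{R\to\infty}\limsup_j\sup_{\mathcal N_j(R)}\varrho_j^2e_j=0,$$
since otherwise a diagonal choice would give a new independent bubble sequence. By (6.1),
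$$\int_{\mathcal N_j(R)}e_j\le C\sup_{\mathcal N_j(R)}(\varrho_j^2e_j)^{3/4}\to0\tag{6.3}$$
in the same double limit. Together with (c) and (6.2), this gives $\theta=\sum_k\int|\nabla\phi_k|^2=\lim\int_D|\nabla f_j|^2$.

Let $g_j=f_j-\sum_k\phi_k((\cdot-z_j^k)/\lambda_j^k)$. The energy of the $k$th rescaled bubble outside $G_j^k(R)$ vanishes in the double limit. With (6.3) and the $C^1$ convergence, this gives $\|\nabla g_j\|_{L^2(D)}\to0$.

Also $\nabla g_j$ is bounded in $L^{2,1/2}(D)$, by (6.1), scale invariance, and the bound $|\nabla\phi_k|\le C(1+|z|^2)^{-1}$. The Lorentz–Sobolev embedding and interpolation now give
$$\operatorname{osc}_Dg_j\le C\|\nabla g_j\|_{L^{2,1}}\le C\|\nabla g_j\|_{L^{2,1/2}}^{1/3}\|\nabla g_j\|_{L^2}^{2/3}\to0.\qquad∎$$

**Proof of Theorem C, part 1.** Localize as in Section 2. By Fatou's lemma, for a.e. $t$ the measures $\omega_j$ at time $t$ are bounded along a subsequence. We may assume they converge to a finite measure $\omega$.

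At $\nu_t$-a.e. $x$, the measure $|\nabla u(t)|^2dx+\nu_t$ has tangent measure $\theta(x,t)\mathcal H^n|_L$. Moreover $r^{1-n}\omega(B_r(x))\to0$ at almost every such point, because a finite measure has finite upper $n$-density $\mathcal H^n$-almost everywhere. Blow up $u_j$ at $x$, at scales tending to zero sufficiently slowly. Proposition 7 applies.

**Part 2.** By (2.1) and $u_t\in L^2$, the energy measures converge as $t\uparrow t_*$. This defines $\nu\ge0$, and (R1) gives $\nu\ll\mathcal H^n$.

The function $|\nabla u(t_*)|^2+\int_0^{t_*}|u_t|^2dt$ is integrable on $M$. It therefore has zero $n$-density at $\mathcal H^n$-a.e. $x$. Fix such a point. Along parabolic blow-ups at $(x,t_*)$, we have $u_t\to0$ in $L^2_{\rm loc}$ up to the final time. By (2.1), the limiting energy measure is independent of time and equals a tangent measure $\bar\nu$ of $\nu$.

By Struwe's monotonicity formula [S, CS], the quantity $s^{-n/2}\int\exp(-|x'|^2/4s)\,d\bar\nu(x')$ depends neither on $s>0$ nor on the blow-up. Uniqueness of Laplace transforms gives $\bar\nu(B_R)=cR^n$, with $c$ independent of the blow-up. So $\nu$ has a finite $n$-density at $x$. If this density is zero, (R2) shows that $x\notin\operatorname{spt}\nu$.

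Thus $\nu$ has positive finite density almost everywhere, and is rectifiable by Preiss' theorem [P]. At $\nu$-a.e. $x$ we then have $\bar\nu=\theta\mathcal H^n|_L$. Since $u_t\to0$ in $L^2_{\rm loc}$ along the blow-ups, there are rescaled times in $(-1,0)$ at which $\omega_j(B_8)\to0$. Proposition 7 applies at these times. ∎
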